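# Kneading operators and entropy rigidity of Anosov diffeomorphisms, the transitive case

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a transitive Anosov diffeomorphism of a closed manifold $M$. We prove that $f$ is topologically conjugate to a toral automorphism if and only if $\exp h_{\rm top}(f)$ is the spectral radius of $f^*$ on the subalgebra of $H^*(M,\mathbb R)$ generated by $H^1$. A second criterion recognises automorphisms of nilmanifolds. The proofs use an operator resembling the kneading operators of Baillif and Baladi to identify the Margulis measure on unstable leaves with the Jacobian of a continuous map to Euclidean space. As an application, the Anosov–Smale conjecture holds for transitive diffeomorphisms of two classes of manifolds: those whose cohomology is generated in degree one on a cofinal family of finite covers, and all closed locally symmetric spaces of nonpositive curvature.

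## 1. Introduction

A diffeomorphism $f$ of a closed connected manifold $M$ is Anosov if there are an invariant splitting $TM=E^s\oplus E^u$ and a number $\theta<1$ with

$$\|Df^n|_{E^s}\|\le C\theta^n,\qquad \|Df^{-n}|_{E^u}\|\le C\theta^n,\qquad n\ge0. \tag{1.1}$$

We write $s$ and $u$ for the ranks of the two bundles, and $\lambda=\exp h_{\rm top}(f)$. Hyperbolic automorphisms of tori, and more generally of nilmanifolds, are the basic examples. The Anosov–Smale conjecture (see [Sm, Fr]) says that there are essentially no others: a power of $f$ should lift, on a finite cover of $M$, to a map topologically conjugate to such an automorphism.

The conjecture is known in the following cases:

- $s$ or $u$ equals one (Franks [Fr], Newhouse [Nw]);
- $M$ is an infranilmanifold (Franks [Fr], Manning [Mn]);
- the spectrum is pinched (Brin–Manning [BM]);
- there is a global product structure with polynomial bounds (Hammerlindl [Ha]).

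All known examples are transitive, and we assume transitivity throughout.

A second line of work excludes given manifolds. Ruelle and Sullivan [RS] showed that, under orientability assumptions, $\lambda$ is an eigenvalue of $f^*$ on $H^u(M,\mathbb R)$. Obstructions coming from cohomology and from the fundamental group were developed by Yano [Ya], Gogolev–Rodriguez Hertz [GR], Gogolev–Lafont [GL] and Neofytidis [Ne]. They are most effective when the self-maps of $M$ are too rigid to produce this eigenvalue. Products of surfaces, which carry products of pseudo-Anosov maps, are not rigid in this sense, and were raised as a problem in [GL]. D. Zhang [Zh] used the Nielsen theory of surfaces to treat the product of two hyperbolic surfaces, and gave sufficient conditions for other products with a surface factor.

Our approach has a parallel in kneading theory. For a piecewise monotone interval map, Milnor and Thurston [MT] read the entropy from the first zero of a kneading determinant, and built from it a semiconjugacy to a map of constant slope. Following Kitaev and Baillif [Bai], Baillif and Baladi [BB] studied, in any dimension, the kneading operators

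$$\mathcal D_k(z)=z\,\mathcal N_k(\mathrm{Id}-z\mathcal M_k)^{-1}\mathcal S_k. \tag{1.2}$$

Here $\mathcal M_k$ is a transfer operator on $k$-forms, $\mathcal S_k$ is a homotopy operator for $d$, and $\mathcal N_k$ is the commutator with $d$ created by a cutoff. The point of (1.2) is that the effect of a cutoff on $(k+1)$-forms is governed by the resolvent *one degree lower*. In [BB] this serves to locate zeroes of dynamical determinants. Following [BB], we work with transfer operators on forms of all degrees, and a series of the form (1.2) appears in Lemma 3. We build a linear model, as Milnor and Thurston did, and then show that the model is faithful.

Let $R_1(f)$ be the spectral radius of $f^*$ on the subalgebra of $H^*(M,\mathbb R)$ generated by $H^1(M,\mathbb R)$.

**Main Theorem.** *Let $f$ be a transitive $C^1$ Anosov diffeomorphism of a closed connected manifold $M$.*

*(1) We have $R_1(f)\le \exp h_{\rm top}(f)$. Equality holds if and only if $f$ is topologically conjugate to a hyperbolic automorphism of a torus.*

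*(2) Let $M$ be orientable, let $B$ be a hyperbolic automorphism of a nilmanifold $X$ of the same dimension, and let $F:M\to X$ be a continuous map of nonzero degree with $F\circ f=B\circ F$. Then $h_{\rm top}(B)\le h_{\rm top}(f)$. Equality holds if and only if $F$ is a finite covering.*

The inequalities are classical (see [SW] for the first). The cases of equality are the new content. They require no assumption on the fundamental group, the higher homotopy groups, the ranks $s,u$, or the rates in (1.1). To our knowledge, the equality case of (1) was previously available only through the classification results listed above.

In particular, if $H^*(M,\mathbb R)$ is generated in degree one and $E^u,E^s$ are orientable, then $M$ is homeomorphic to a torus. Section 5 draws further consequences.

**Turning a measure into coordinates**

Suppose that $R_1(f)=\lambda$. The Ruelle–Sullivan class is then a product of $u$ classes of degree one. A construction of Franks [Fr] integrates these classes to a continuous map $\phi$ from the universal cover to $\mathbb R^u$, constant on stable leaves. This map has no a priori differentiability. For a general pseudo-Anosov map, the analogous functions are typically fractal.

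The kneading formula (Lemma 3) shows that the Jacobian of $\phi$ along unstable leaves is the Margulis measure. Hence all local degrees of $\phi$ are positive. A volume count shows that $\phi$ collapses no continuum, and a minimal degree argument finds one open set on which $\phi$ is injective. Since stable leaves are dense, $\phi$ is then locally injective on every unstable leaf.

Three of these steps have relatives elsewhere. The convergence of degree functions recalls the work of Züst [Zu] and Olbermann [Ol] on Hölder maps. The volume count recalls the theory of self-affine tiles [LW]. The degree argument is a simple case of the Titus–Young theory of light sense-preserving maps [TY]. We give direct proofs.

**Further questions – beyond the transitive case**

We do not prove the Anosov–Smale conjecture in general. Part (1) gives no conclusion when the Ruelle–Sullivan class lies outside the subalgebra generated by $H^1$, for example on a simply connected manifold. Part (2) reduces the transitive conjecture to the existence of a suitable factor, but does not produce one. Transitivity is used in an essential way, and we prove nothing without it.

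**Contents of the paper**

Section 2 recalls the Margulis measures and proves the kneading formula. Section 3 states three axioms and shows that they force $\phi$ to be a local homeomorphism on unstable leaves (Theorem 8). In Section 4 we check the axioms and prove the Main Theorem. Section 5 contains the applications.

## 2. Preliminaries – the kneading formula for the Margulis measure

**Notations and basic data**

By structural stability, $f$ is topologically conjugate to a $C^\infty$ Anosov diffeomorphism, so we assume that $f$ is $C^\infty$. Fix a Riemannian metric. Let $\widetilde M$ be the universal cover and $\Gamma$ its deck group. We also write $f$ for a lift to $\widetilde M$, and regard forms on $M$ as $\Gamma$-invariant forms on $\widetilde M$. Cohomology has real coefficients.

Stable and unstable leaves are immersed Euclidean spaces. So every leaf in $\widetilde M$ projects bijectively to a leaf in $M$, and has trivial stabiliser in $\Gamma$. We write $\operatorname{dist}$ for the distance along a leaf, and balls in a leaf refer to this distance. A *box* is a small local product neighbourhood, foliated by stable and unstable *plaques*.

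The sup norm is denoted by $\|\cdot\|$. The letters $c,C$ denote positive constants, and $C_Q$ may depend on a compact set $Q$. The symbol $P_n$ denotes a quantity bounded by a polynomial in $n$. All of these may change from line to line.

We say that $f$ is *oriented* if $E^s$ and $E^u$ carry $Df$-invariant orientations. Some power of $f$ lifts to any given connected finite cover, because $\Gamma$ has finitely many subgroups of each index. The lift has dense periodic points, so it is transitive. It has the same entropy as that power of $f$, and pull-back to the cover is injective on cohomology. In particular, some power of $f$ has an oriented lift.

**The transfer operators $\mathcal M_k$ – Homotopy operator $\mathcal S$**

Let $\mathcal M=\mathcal M_k$ be the pull-back $f^*$ on $k$-forms. Identify cohomology classes with harmonic forms, and let $\mathcal H$ be the harmonic projector. The action of $f$ on cohomology is then $A=\mathcal H\mathcal M$.

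Let $\mathcal S=d^*G$, where $G$ is the Green operator. Its kernel is integrable, uniformly in each variable, so $\mathcal S$ is bounded for the sup norm. It satisfies

$$d\mathcal S+\mathcal Sd=\mathrm{Id}-\mathcal H. \tag{2.1}$$

For harmonic $a$, this gives $\mathcal Ma=Aa+d\mathcal S\mathcal Ma$. By induction,

$$\mathcal M^nA^{-n}a=a+d\sum_{j=0}^{n-1}\mathcal M^j\mathcal S\mathcal MA^{-1-j}a. \tag{2.2}$$

*In the rest of Section 2, and in Section 3, $f$ is oriented.*

**Margulis measures – The Ruelle–Sullivan current**

We use the following classical facts. They are due to Sinai, Margulis, Bowen, and Ruelle–Sullivan; see [Si, RS] and [KH, Chapters 18 and 20].

**Theorem 0.**

*(1) Every stable leaf is dense in $M$, and $\lambda^{-n}\#\operatorname{Fix}f^n\to1$.*

*(2) The unstable leaves carry Radon measures $m$ which are positive on nonempty open sets, are invariant under stable holonomy, and satisfy $m(fE)=\lambda m(E)$. The masses of unit balls lie between two positive constants.*

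*(3) The measure of maximal entropy $\mu$ is mixing. In each box it is the product of $m$ and the analogous measure $m^s$ on stable leaves.*

*(4) Integration of $u$-forms over unstable plaques, followed by integration against $m^s$, defines a closed current $\mathcal C$. Its homology class is nonzero, and $\mathcal C(\mathcal M\omega)=\lambda\,\mathcal C(\omega)$.*

**Lemma 1 (Growth of forms).** *Let $Q$ be a compact subset of an unstable leaf $L$, and let $\omega$ be a continuous $k$-form on $M$.*

*(1) With respect to the Riemannian volume of $L$,*

$$\int_Q|\mathcal M^n\omega|\le
\begin{cases}C_Q\,\lambda^n\|\omega\|&\text{if }k=u,\\ C_Q\,(\theta\lambda)^n\|\omega\|&\text{if }k\ne u.\end{cases} \tag{2.3}$$

*The same bounds hold for the integral over $M$.*

*(2) If $k=u$ and $g$ is a continuous function on $L$ supported in $Q$, then*

$$\lambda^{-n}\int_Lg\,\mathcal M^n\omega\longrightarrow\mathcal C(\omega)\int g\,dm. \tag{2.4}$$

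*Proof of Lemma 1.* Let $J_n$ be the Jacobian of $f^n$ along $E^u$. Use an equivalent continuous metric making $E^s$ and $E^u$ orthogonal. Then $Df^n$ has $u$ singular values at least $c\theta^{-n}$, with product comparable to $J_n$, and the others are at most $C\theta^n$. Hence $|\mathcal M^n\omega|\le CJ_n\|\omega\|$, with an extra factor $\theta^n$ if $k\ne u$.

Take a maximal subset of $f^nQ$ whose points are at mutual distances at least $2$. The open unit balls about these points are disjoint. They lie in $f^nQ'$, where $Q'$ is a fixed compact neighbourhood of $Q$. By Theorem 0(2), there are at most $C\lambda^nm(Q')$ of them. The balls of radius $2$ cover $f^nQ$, so

$$\int_QJ_n=\operatorname{vol}(f^nQ)\le C_Q\lambda^n.$$

This proves (2.3), with a uniform constant when $Q$ is a unit ball. The bound over $M$ follows because volume has bounded conditional densities on unstable plaques.

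For (2), a partition of unity reduces us to $\omega$ supported inside a box. Choose a continuous function $\chi$, supported in the box, with $\int_P\chi\,dm=\int_P\omega$ for every unstable plaque $P$. Then $\int\chi\,d\mu=\mathcal C(\omega)$.

The support of $g\circ f^{-n}$ meets $O(\lambda^n)$ plaques, and the oscillation of this function on each of them tends to zero uniformly. Therefore

$$\lambda^{-n}\int_Lg\,\mathcal M^n\omega=\int g\cdot(\chi\circ f^n)\,dm+o(1).$$

We may assume that $g$ is supported in one plaque. Extend it to a box, constantly along stable plaques, and divide by their $m^s$-mass. Since $f^n$ contracts stable plaques, the last integral differs by $o(1)$ from the corresponding integral against $\mu$. Mixing gives (2.4). $\square$

The next lemma is known in substance. We include the short proof, which compares the Lefschetz count of periodic points with the spectra in the different degrees.

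**Lemma 2 (The leading eigenvalue).** *The number $\lambda$ is an algebraically simple eigenvalue of $A$ on $H^*(M)$, and it occurs in degree $u$. All other eigenvalues have smaller modulus. There is a unique eigenvector $\kappa$ for $\lambda$ with $\mathcal C(\kappa)=1$.*

*Proof of Lemma 2.* The projector $\mathcal H$ is bounded on $L^1$. By Lemma 1, the spectral radius of $A$ on $H^k$ is therefore at most $\theta\lambda$ for $k\ne u$.

Since $f$ preserves the orientation of $E^u$, every fixed point of $f^n$ has index $(-1)^u$. The Lefschetz formula and Theorem 0(1) give

$$\operatorname{tr}(A^n|_{H^u})=\lambda^n+o(\lambda^n).$$

Let $\mu_i$ be the eigenvalues on $H^u$, repeated with multiplicity. The rational function

$$\sum_i\frac{1}{1-z\mu_i}-\frac1{1-z\lambda}$$

has Taylor coefficients $o(\lambda^n)$, so it has no pole in $|z|\le1/\lambda$. This proves the spectral claims.

Finally, $\mathcal C$ defines a nonzero left eigenvector for the simple eigenvalue $\lambda$. It cannot vanish on the right eigenvector. $\square$

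**Kneading operators $\mathcal D_g(z)$**

Let $g$ be a $C^1$ function on an unstable leaf $L$, supported in a compact set $Q$. The commutator of $d$ with multiplication by $g$ is $\mathcal N_g=dg\wedge\cdot\,$. In analogy with (1.2), set

$$\mathcal D_g(z)=z\,\mathcal N_g(\mathrm{Id}-z\mathcal M_{u-1})^{-1}\mathcal S
=\sum_{j\ge0}z^{j+1}\mathcal N_g\mathcal M^j\mathcal S. \tag{2.5}$$

This operator maps smooth $u$-forms on $M$ to integrable $u$-forms on $L$. By (2.3) in degree $u-1$, the series converges for $|z|<1/(\theta\lambda)$. In particular it converges at $z=1/\lambda$, the reciprocal of the leading eigenvalue in degree $u$.

**Lemma 3 (Kneading formula).** *We have*

$$\int g\,dm=\int_Lg\,\kappa-\int_L\mathcal D_g(1/\lambda)\,\mathcal M\kappa. \tag{2.6}$$

*Moreover, for every smooth closed form $\omega$ cohomologous to $\kappa$,*

$$\Big|\lambda^{-n}\int_Lg\,\mathcal M^n\omega-\int g\,dm\Big|\le C_Q\,\theta^n\,\|dg\|\,(1+\|\omega\|). \tag{2.7}$$

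*Proof of Lemma 3.* By (2.1), $\omega=\kappa+d\mathcal S\omega$. Apply (2.2) to $\kappa$ and integrate by parts on $L$:

$$\lambda^{-n}\int_Lg\,\mathcal M^n\omega=\int_Lg\,\kappa
-\sum_{j=0}^{n-1}\lambda^{-1-j}\int_L\mathcal N_g\mathcal M^j\mathcal S\mathcal M\kappa
-\lambda^{-n}\int_L\mathcal N_g\mathcal M^n\mathcal S\omega.$$

By (2.3), the $j$th term of the sum is at most $C_Q\theta^j\|dg\|$ in absolute value, and the last term is at most $C_Q\theta^n\|dg\|\,\|\omega\|$. By (2.4), the left side tends to $\int g\,dm$. Both claims follow. $\square$

The exponential rate in (2.7) is what we need. It will be applied to forms $\omega$ and test functions $g$ whose norms both grow with $n$.

## 3. Linearisation along unstable leaves

**The Axioms**

Write $dy=dy_1\wedge\dots\wedge dy_u$ for the volume form of $\mathbb R^u$, and $\operatorname{Leb}$ for Lebesgue measure. Suppose that $\Gamma$ acts on $\mathbb R^u$ by diffeomorphisms preserving $dy$. Suppose also that we are given $\Gamma$-equivariant maps

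$$\phi_n,\ \phi:\widetilde M\to\mathbb R^u,$$

with $\phi_n$ smooth and $\phi$ continuous. We make three assumptions.

**Axiom 1.** The map $\phi$ is constant on stable leaves. There is $\tau<1$ such that, on every compact subset $Q$ of an unstable leaf,

1. $|\phi_n-\phi|\le C_Q\tau^n$;
2. $|\phi(x)-\phi(x')|\le C_Q\tau^n$ whenever $\operatorname{dist}(f^nx,f^nx')\le2$.

**Axiom 2.**

1. We have $\phi_n^*dy=\lambda^{-n}\mathcal M^n\omega_n$, where $\omega_n$ is a smooth closed form on $M$, cohomologous to $\kappa$, with $\|\omega_n\|\le P_n$.
2. There is a smooth homotopy $\Phi:[0,1]\times\widetilde M\to\mathbb R^u$ from $\phi_n$ to $\phi_{n+1}$ such that, at time $t$, the form $\iota_{\partial_t}\Phi^*dy$ equals $\lambda^{-n}\mathcal M^n\beta_{n,t}$. Here $\beta_{n,t}$ is a $(u-1)$-form on $M$ with $\|\beta_{n,t}\|\le P_n$.

**Axiom 3.** For every unstable leaf $L$ and every $y\in\mathbb R^u$ there are Borel sets $\Pi_n(L,y)$ with $\operatorname{Leb}\Pi_n(L,y)\le P_n\lambda^{-n}$, uniformly in $L$ and $y$, such that

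$$x,x'\in L,\quad \operatorname{dist}(f^nx,f^nx')\le2\quad\Longrightarrow\quad\phi(x')\in\Pi_n(L,\phi(x)).$$

These axioms are in force for the rest of the section, and $L$ denotes an unstable leaf in $\widetilde M$. Since $f$ is Lipschitz, Axiom 1(2) implies that $\phi|_L$ is locally Hölder.

**The Jacobian of $\phi$**

**Lemma 4 (Convergence of Jacobians).** *Let $g\in C^1_c(L)$. The signed measures*

$$\nu_n=(\phi_n)_*\big(g\,\phi_n^*dy|_L\big)$$

*converge in total variation to $\phi_*(g\,m)$. In particular, $\phi_*(g\,m)$ is absolutely continuous.*

*Proof of Lemma 4.* Fix $\psi\in C_c^\infty(\mathbb R^u)$. We first identify the weak limit. The function $G=g\cdot\psi\circ\phi$ is Hölder on $L$, with some exponent $\alpha>0$. Mollification gives $C^1$ functions $G_n$, supported in a fixed compact set $Q$, with

$$\|dG_n\|\le C\theta^{-n/2},\qquad \|G_n-G\|\le C\theta^{\alpha n/2}.$$

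By Axiom 2(1) and (2.3), the total variation of $\phi_n^*dy$ on $Q$ is at most $P_n$. By Axiom 1(1), the function $g\cdot\psi\circ\phi_n$ is exponentially close to $G$, hence to $G_n$. Using (2.7) for the second equality, we get

$$\int\psi\,d\nu_n=\int_LG_n\,\phi_n^*dy+o(1)=\int G_n\,dm+o(1)=\int G\,dm+o(1).$$

Thus $\nu_n$ converges to $\phi_*(g\,m)$ in the sense of distributions.

Next, the form $\psi\,dy$ is closed. The homotopy formula and Axiom 2(2) give

$$\phi_{n+1}^*(\psi\,dy)-\phi_n^*(\psi\,dy)=d\int_0^1(\psi\circ\Phi_t)\,\lambda^{-n}\mathcal M^n\beta_{n,t}\,dt.$$

Multiply by $g$ and integrate by parts on $L$. The estimate (2.3) in degree $u-1$ yields

$$\Big|\int\psi\,d\nu_{n+1}-\int\psi\,d\nu_n\Big|\le C_Q\,P_n\,\theta^n\,\|dg\|\,\|\psi\|.$$

So $(\nu_n)$ is a Cauchy sequence for the total variation norm. Each $\nu_n$ is absolutely continuous by the area formula, and hence so is the limit. $\square$

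For a relatively compact open set $U\subset L$ and $y\notin\phi(\partial U)$, let $\deg(U,y)$ be the Brouwer degree of $\phi|_U$ at $y$. Call $(U,y)$ *admissible* if $y\in\phi(U)\setminus\phi(\partial U)$.

**Lemma 5 (Positivity of degrees).** *On $\mathbb R^u\setminus\phi(\partial U)$, the measure $\phi_*(m|_U)$ has density $\deg(U,\cdot)$. If $(U,y)$ is admissible, then $\deg(U,y)\ge1$.*

*Proof of Lemma 5.* Let $V$ be an open ball whose closure is disjoint from $\phi(\partial U)$, and let $\psi\in C_c^\infty(V)$. The set $U\cap\phi^{-1}(\overline V)$ is compact. Choose $g\in C_c^1(U)$ equal to $1$ on it.

For large $n$, the function $\psi\circ\phi_n$ on $U$ is supported in this compact set, and $\phi_n$ has the same degree as $\phi$ on $\operatorname{supp}\psi$. Hence

$$\int\psi\,d\nu_n=\int_U\phi_n^*(\psi\,dy)=\int\psi(y)\deg(U,y)\,dy.$$

Lemma 4 gives the first claim.

If $(U,y)$ is admissible, take $V$ centred at $y$. Then $U\cap\phi^{-1}(V)$ is nonempty and open, so it has positive measure. The degree is constant on $V$, and must therefore be positive. $\square$

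**From positivity to injectivity**

So far we do not know that admissible pairs exist. Once one is found, the following observation spreads its properties everywhere.

**Sublemma.** *Let $U_0$ be a nonempty open subset of an unstable leaf. Every $x\in\widetilde M$ has a neighbourhood $U$ in its unstable leaf with the following property. There are $\gamma\in\Gamma$ and an $m$-preserving homeomorphism $H$ from $U$ onto an open subset of $U_0$ such that $\phi|_U=\gamma\circ\phi\circ H$.*

*Proof of the Sublemma.* The projection to $M$ of the stable leaf of $x$ is dense. By the local product structure, it meets the projection of $U_0$. So the stable leaf of $x$ meets $\gamma U_0$ for some $\gamma\in\Gamma$.

Let $H$ be the stable holonomy from a neighbourhood of $x$ into $\gamma U_0$, followed by $\gamma^{-1}$. The claim follows from Theorem 0(2), the equivariance of $\phi$, and its constancy on stable leaves. $\square$

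**Lemma 6 (Bounded density).** *Admissible pairs exist. For every compact subset $Q$ of an unstable leaf,*

$$\phi_*(m|_Q)\le C_Q\operatorname{Leb}. \tag{3.1}$$

*Proof of Lemma 6.* Fix a point of $L$, and let $D_t$ be the open ball of radius $t$ about it. The monotone function $t\mapsto m(D_t)$ is differentiable at some $t>0$. For this $t$, put $D=D_t$. The $\epsilon$-neighbourhood of $\partial D$ then has measure $O(\epsilon)$.

Take a maximal subset of $f^n(\partial D)$ whose points are at mutual distances at least $2$. The unit balls about these points are disjoint. Their preimages under $f^n$ each have measure at least $c\lambda^{-n}$, and lie within distance $C\theta^n$ of $\partial D$. So there are at most $C(\theta\lambda)^n$ such points.

The balls of radius $2$ about them cover $f^n(\partial D)$. By Axiom 3,

$$\operatorname{Leb}\phi(\partial D)\le C(\theta\lambda)^nP_n\lambda^{-n}\longrightarrow0.$$

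Thus $\phi(\partial D)$ is a null set. By Lemma 4, $m$-almost every $x\in D$ satisfies $\phi(x)\notin\phi(\partial D)$. For such an $x$, the pair $(D,\phi(x))$ is admissible.

Choose a ball $V$ about $\phi(x)$ disjoint from $\phi(\partial D)$, and put $U_0=D\cap\phi^{-1}(V)$. Lemma 5 gives

$$\phi_*(m|_{U_0})\le\deg(D,\phi(x))\operatorname{Leb}.$$

Since $\Gamma$ preserves $\operatorname{Leb}$, the Sublemma gives the same bound near every point of every unstable leaf. A finite covering of $Q$ proves (3.1). $\square$

**Lemma 7 (No continuum is collapsed).** *Every compact connected subset of $L$ on which $\phi$ is constant is a single point.*

*Proof of Lemma 7.* Suppose that $K\subset L$ is compact and connected, has more than one point, and satisfies $\phi(K)=\{y\}$. The connected set $f^nK$ has diameter at least $c\theta^{-n}$. It therefore contains at least $c\theta^{-n}$ points at mutual distances at least $2$.

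Let $E_n$ be the preimage under $f^n$ of the union of the unit balls about these points. Then

$$m(E_n)\ge c\,\theta^{-n}\lambda^{-n}.$$

All the $E_n$ lie in a fixed compact neighbourhood of $K$, and Axiom 3 gives $\phi(E_n)\subset\Pi_n(L,y)$. By (3.1), $m(E_n)\le P_n\lambda^{-n}$. The two bounds are incompatible for large $n$. $\square$

**Main result on unstable leaves**

**Theorem 8.** *Under Axioms 1, 2 and 3, the restriction of $\phi$ to every unstable leaf is a local homeomorphism.*

*Proof of Theorem 8.* By Lemmas 5 and 6, we may choose an admissible pair $(U,y)$ of minimal degree $k\ge1$. Let $V$ be a ball about $y$ disjoint from $\phi(\partial U)$. We claim that $\phi$ is injective on the nonempty open set $U_0=U\cap\phi^{-1}(V)$.

Otherwise, for some $y'\in V$, the compact set $Z=U\cap\phi^{-1}(y')$ has at least two points. By Lemma 7 it is disconnected. Write it as a disjoint union of nonempty compact sets $Z_1,Z_2$. Choose disjoint open neighbourhoods $U_i$ of $Z_i$, with closures in $U$.

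Both pairs $(U_i,y')$ are admissible. Additivity of the degree gives

$$k=\deg(U,y')=\deg(U_1,y')+\deg(U_2,y')\ge2k,$$

a contradiction. This proves the claim.

By the Sublemma, $\phi$ is locally injective on every unstable leaf. Invariance of domain completes the proof. $\square$

## 4. Application to tori and nilmanifolds

**Integrating classes of degree one**

In this subsection $f$ need not be oriented. For $r>0$, let $V_r\subset H^1(M)$ be the real invariant subspace corresponding to the eigenvalues of $A$ of modulus $r$. Thus $|A^{-n}a|\le P_nr^{-n}|a|$ on $V_r$.

For $r>1$ and $a\in V_r$, let $\xi_0^a$ be the primitive of $a$ on $\widetilde M$ that vanishes at a fixed base point. Set

$$\xi_n^a=\xi_0^a+\sum_{j=0}^{n-1}\mathcal M^j\mathcal S\mathcal MA^{-1-j}a. \tag{4.1}$$

The sum involves the iterates of $\mathcal M$ on functions, again one degree lower. Its limit is the function constructed by Franks [Fr].

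**Lemma 9 (Franks functions).** *We have $d\xi_n^a=\mathcal M^nA^{-n}a$. The functions $\xi_n^a$ converge uniformly to a function $\xi^a$, and $\|\xi^a-\xi_n^a\|\le P_nr^{-n}$. Moreover:*

*(1) $\xi^a(\gamma x)=\xi^a(x)+\langle a,\gamma\rangle$ for $\gamma\in\Gamma$, and $\xi^a\circ f-\xi^{Aa}$ is constant.*

*(2) If $x,x'$ lie on the same stable or unstable leaf, then*

$$|\xi^a(x)-\xi^a(x')|\le P_nr^{-n}\big(1+\operatorname{dist}(f^nx,f^nx')\big). \tag{4.2}$$

*In particular, $\xi^a$ is constant on stable leaves.*

*Proof of Lemma 9.* The formula for $d\xi_n^a$ is (2.2). The $j$th term in (4.1) is a function on $M$ of norm at most $P_jr^{-j}$. This gives the convergence and the equivariance.

The functions $\xi_n^a\circ f$ and $\xi_{n+1}^{Aa}$ have the same differential, which gives the rest of (1). Finally, $\xi_n^a(x')-\xi_n^a(x)$ is the integral of $A^{-n}a$ along a path from $f^nx$ to $f^nx'$. This proves (4.2). $\square$

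**Checking Axioms 1, 2 and 3**

**Lemma 10.** *We have $R_1(f)\le\lambda$. If equality holds, there are linearly independent classes $a_i\in V_{r_i}$, with $r_i>1$ for $1\le i\le u$, such that*

$$\phi=(\xi^{a_1},\dots,\xi^{a_u})$$

*is a local homeomorphism on every unstable leaf.*

*Proof of Lemma 10.* The inequality follows from Lemma 2, applied to an oriented lift of a power of $f$.

The algebra generated by $H^1$ is the sum of the invariant subspaces $V_{r_1}\cdots V_{r_k}$. On such a subspace, all eigenvalues have modulus $r_1\cdots r_k$. If $R_1(f)=\lambda$, there is therefore a nonzero product $a_1\cdots a_k$ with $a_i\in V_{r_i}$ and $r_1\cdots r_k=\lambda$. Its factors are linearly independent.

Lemma 2, applied to the lift, gives $k=u$. Omitting $a_i$ leaves a nonzero class of degree $u-1$ associated with the modulus $\lambda/r_i$. Lemma 2 then gives $r_i>1$.

Passing to an oriented lift of $f^q$, with the lifted metric, does not change the forms $d\xi_{qn}^a$. So it changes $\phi$ only by an additive constant, and we may assume that $f$ is oriented. After rescaling $a_1$, we have $a_1\cdots a_u=\kappa$ in cohomology.

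Let $\Gamma$ act on $\mathbb R^u$ by the translations $(\langle a_i,\gamma\rangle)_i$, and put $\phi_n=(\xi_n^{a_i})_i$. Axiom 1 follows from Lemma 9. Axiom 3 follows from (4.2): take for $\Pi_n(L,y)$ a rectangle centred at $y$ with sides $P_nr_i^{-n}$.

Axiom 2(1) holds with

$$\omega_n=\lambda^n\,A^{-n}a_1\wedge\dots\wedge A^{-n}a_u.$$

For Axiom 2(2), take $\Phi_t=(1-t)\phi_n+t\phi_{n+1}$. Its $i$th component satisfies

$$\partial_t\Phi_t^i=\mathcal M^n\big[\mathcal S\mathcal MA^{-1-n}a_i\big],\qquad
d\Phi_t^i=\mathcal M^n\big[(1-t)A^{-n}a_i+t\mathcal MA^{-1-n}a_i\big].$$

Both brackets are defined on $M$ and have norm at most $P_nr_i^{-n}$. The form $\iota_{\partial_t}\Phi^*dy$ is a sum of $u$ products, each having one such factor for every $i$. Since $r_1\cdots r_u=\lambda$, Axiom 2(2) holds. Theorem 8 applies. $\square$

**Completing the proof of the Main Theorem**

*Proof of part (1).* For a toral automorphism, $\lambda$ is the product of the moduli of the expanding eigenvalues, and so equals $R_1(f)$. Conversely, assume that $R_1(f)=\lambda$, and take $\phi$ from Lemma 10.

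In a small box, $\phi$ is constant on stable plaques and is a chart on unstable plaques. By equivariance and compactness, there is $\epsilon>0$ such that every $x$ has a neighbourhood in its unstable plaque mapped homeomorphically onto the ball of radius $\epsilon$ about $\phi(x)$. Hence $\phi$ restricts on each unstable leaf to a covering of $\mathbb R^u$, and so to a homeomorphism.

For $v\in\mathbb R^u$, let $T_vx$ be the point of the unstable leaf of $x$ with $\phi(T_vx)=\phi(x)+v$. This defines an action of $\mathbb R^u$. The boxes show that it is jointly continuous for small $v$, and the group law gives continuity everywhere. For any $y\in\mathbb R^u$, the map

$$\mathbb R^u\times\phi^{-1}(y)\to\widetilde M,\qquad (v,x)\mapsto T_vx,$$

is a homeomorphism. So $\phi^{-1}(y)$ is connected. It meets each small box in at most one stable plaque. It is therefore a single stable leaf, with its leaf topology. In particular, $\widetilde M$ is contractible.

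If $\gamma\in\Gamma$ acts trivially on $\mathbb R^u$, then it preserves this leaf, so $\gamma=1$. Thus $\Gamma$ embeds in $\mathbb R^u$ and is free abelian. The closed aspherical manifold $M$ is consequently homotopy equivalent to the torus of dimension $u+s$, and $H^*(M)$ is the exterior algebra of $H^1(M)$.

By Lemma 2 on a cover, the spectral radius on this algebra is attained only in degree $u$. So $A$ has exactly $u$ expanding eigenvalues on $H^1$, and none of modulus one. The $a_i$ form a basis of the expanding subspace.

Since $|\det A|=1$, we also have $R_1(f^{-1})=\lambda$. Apply the same argument to $f^{-1}$. It gives a map $\phi':\widetilde M\to\mathbb R^s$, built from a basis of the contracting subspace of $H^1$, which is a homeomorphism on every stable leaf. The fibres of $\phi$ are the stable leaves, so

$$(\phi,\phi'):\widetilde M\longrightarrow\mathbb R^{u+s}\cong H_1(M,\mathbb R)$$

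is a continuous equivariant bijection. It descends to a homeomorphism from $M$ to $H_1(M,\mathbb R)/H_1(M,\mathbb Z)$.

By Lemma 9(1), this homeomorphism conjugates $f$ to an affine map with hyperbolic linear part. Such a map has a fixed point, and a translation makes it linear. $\square$

*Proof of part (2).* The map $F$ is onto, so $h_{\rm top}(B)\le h_{\rm top}(f)$. Finite coverings preserve entropy. Assume conversely that the entropies are equal. It is enough to show that $F$ is a local homeomorphism, so we may pass to powers and to a finite cover of $M$.

Write $X=\Lambda\backslash N$, with $N$ simply connected and nilpotent. Let $N^+$ and $N^-$ be the expanding and contracting subgroups of $B$. Multiplication $N^+\times N^-\to N$ is a diffeomorphism. We may assume that $f$ is oriented and that $B$ preserves the orientations of $N^\pm$.

The space $Y=N/N^-$ is diffeomorphic to $N^+$. It has an $N$-invariant volume form, which is the standard form $dy$ in suitably scaled exponential coordinates. The automorphism $B$ multiplies this form by $\exp h_{\rm top}(B)=\lambda$. Let $\pi:N\to Y$ be the projection.

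The form $\pi^*dy$ is closed and left-invariant, so it defines a class $\kappa_X\in H^*(X)$. Its product with the analogous class for $N/N^+$ is represented by a volume form. Thus $\kappa_X\ne0$. Since $F$ has nonzero degree, $F^*\kappa_X\ne0$. Lemma 2 shows that $\dim Y=u$, and that we may rescale a coordinate so that $F^*\kappa_X=\kappa$.

Choose a lift $\widetilde F:\widetilde M\to N$. Then $\widetilde F\circ f=\widetilde B\circ\widetilde F$, where $\widetilde B(g)=g_0B(g)$ for some $g_0\in\Lambda$. The group $\Gamma$ acts on $Y$ through $F_*:\Gamma\to\Lambda$. Put $\phi=\pi\circ\widetilde F$. For all $n\in\mathbb Z$,

$$\widetilde F(f^nx)^{-1}\widetilde F(f^nx')=B^n\big(\widetilde F(x)^{-1}\widetilde F(x')\big).$$

The map $\widetilde F$ is uniformly continuous for a left-invariant metric. Hence it sends stable leaves into cosets $gN^-$, and unstable leaves into cosets $gN^+$. There is also a compact set $K\subset N^+$ such that, on unstable leaves,

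$$\operatorname{dist}(f^nx,f^nx')\le2\quad\Longrightarrow\quad\widetilde F(x')\in\widetilde F(x)\,B^{-n}(K). \tag{4.3}$$

So $\phi$ is constant on stable leaves, and Axiom 1(2) holds.

The projection $\pi$ is injective on each coset $gN^+$. On a given unstable leaf, $\widetilde F(x)$ is therefore determined by $\phi(x)$. The set $\pi(\widetilde F(x)B^{-n}K)$ has volume $C\lambda^{-n}$, so (4.3) gives Axiom 3.

Let $F_0$ be a smooth map close to $F$. It has a lift $\widetilde F_0=\widetilde F\cdot b$, with $b:M\to N$ continuous. Write $b=b^+b^-$ with $b^\pm\in N^\pm$, and define

$$\widetilde F_n=\widetilde B^{-n}\circ\widetilde F_0\circ f^n,\qquad
\phi_n=\pi\circ\widetilde F_n=\pi\big(\widetilde F\cdot B^{-n}(b^+\circ f^n)\big).$$

These maps are smooth and equivariant. The last expression gives Axiom 1(1). Axiom 2(1) holds with $\omega_n=\phi_0^*dy$ for all $n$.

Finally, $\widetilde F_0^{-1}\widetilde F_1$ is a smooth $\Gamma$-invariant function with values in $N$. So

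$$\Psi_t=\pi\big(\widetilde F_0\exp(t\log(\widetilde F_0^{-1}\widetilde F_1))\big)$$

is an equivariant homotopy from $\phi_0$ to $\phi_1$. The homotopy $\widetilde B^{-n}\circ\Psi_t\circ f^n$ satisfies Axiom 2(2), with $\beta_{n,t}=\iota_{\partial_t}\Psi^*dy$.

By Theorem 8, in a small box the coset $\widetilde F(x)N^-$ determines the stable plaque of $x$. The same argument for $f^{-1}$ and $B^{-1}$ shows that $\widetilde F(x)N^+$ determines its unstable plaque. Thus $F$ is locally injective. By invariance of domain and compactness, it is a finite covering. $\square$

## 5. Application to manifolds without transitive Anosov diffeomorphisms

**Corollary 11.** *Suppose that every finite cover of $M$ is finitely covered by a manifold $M'$ such that $H^k(M')$ is spanned by products of degree-one classes for all $1\le k\le\frac12\dim M$. Then every transitive Anosov diffeomorphism of $M$ has a power which lifts, on a finite cover, to a map topologically conjugate to a toral automorphism.*

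*Proof of Corollary 11.* Replacing $f$ by $f^{-1}$ if needed, assume that $u\le\frac12\dim M$. Choose $M'$ above a cover on which $E^s$ and $E^u$ are orientable, and take an oriented lift of a power of $f$. By Lemma 2, the exponential of its entropy is an eigenvalue on $H^u(M')$. Apply part (1) of the Main Theorem. $\square$

Call a manifold a *surface product* if it is a product of closed orientable aspherical surfaces and circles.

**Corollary 12.** *None of the following manifolds carries a transitive Anosov diffeomorphism:*

1. *a surface product with at least one hyperbolic factor;*
2. *a connected sum of two or more surface products of dimension at least three;*
3. *a closed locally symmetric space of nonpositive curvature which is not flat;*
4. *a closed four-manifold with a Thurston geometry which is not finitely covered by a torus.*

Part (1) overlaps with [Zh], and we claim no priority for the cases treated there. In part (3), the removal of the rigid factors is an argument of the kind used in [GL]. Part (4) rests on [Ne].

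*Proof of Corollary 12.* (1) Every finite-index subgroup of a product contains a product of finite-index subgroups. So every finite cover of a surface product is covered by a surface product, whose cohomology is generated in degree one. Corollary 11 would make $\Gamma$ virtually abelian, which it is not.

(2) Write $\Gamma=\Gamma_1*\dots*\Gamma_r$, and let $\Gamma'$ be a normal subgroup of finite index. In each $\Gamma_i$, choose a normal finite-index subgroup $\Gamma_i'\subset\Gamma'$ which is a product of subgroups of its factors. Intersect $\Gamma'$ with the kernel of $\Gamma\to\prod_i\Gamma_i/\Gamma_i'$.

The corresponding cover is a connected sum of surface products and copies of $S^1\times S^{\dim M-1}$. In degrees $2\le k\le\dim M-2$, its cohomology is spanned by classes pulled back from the surface products. Corollary 11 applies, and again $\Gamma$ is not virtually abelian.

(3) By Eberlein's splitting theorem [Eb] and the decomposition of lattices into irreducible factors, $M$ has a cofinal family of finite covers of the form

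$$\mathbb T^m\times X_1\times\dots\times X_r,\qquad r\ge1.$$

Here the $X_i$ are orientable irreducible locally symmetric spaces of noncompact type. Assume that $M$ is such a product and that $f$ is oriented. Write $M=P\times X$, where $X$ is the product of the $X_i$ of dimension greater than two, and $P$ is a surface product.

The centre of $\Gamma$ is $\mathbb Z^m$. The groups $\pi_1X_i$ are centreless and directly indecomposable, so every automorphism of $\Gamma/\mathbb Z^m$ permutes them. By Mostow rigidity [Mo], those with $\dim X_i>2$ have finite outer automorphism group. After passing to a power of $f$, the projection $p:M\to X$ therefore satisfies $p\circ f\simeq p$.

Filter $H^*(M)=H^*(P)\otimes H^*(X)$ by the degree in $X$. The map $A$ commutes with multiplication by $p^*H^*(X)$. On the associated graded space it thus acts as $A_P\otimes\mathrm{Id}$, for some graded automorphism $A_P$ of $H^*(P)$.

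If $\dim X>0$, every eigenvalue of $A$ then occurs in two different degrees, contradicting Lemma 2. So $M=P$, and (1) applies.

(4) Neofytidis [Ne] proved that a closed geometric four-manifold with a transitive Anosov diffeomorphism is finitely covered by a product of two aspherical surfaces. By (1), both may be taken to be tori. $\square$
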